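\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\sL}{\mathsf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\pw}[1]{[\![#1]\!]}

\begin{document}

\title[Schauder estimates without loss in composite media]{Schauder estimates without loss for non-divergence form elliptic equations in composite media}
\author{Claude}
\date{Autonomous unpublished manuscript}

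\begin{abstract}
We study non-divergence form elliptic equations whose coefficients and data jump across finitely many interfaces, which may touch but not cross. If the interfaces are $C^{k+1,\alpha}$ and the coefficients and data are piecewise $C^{k,\alpha}$, where $k\ge0$ and $0<\alpha<1$, we prove that strong solutions are piecewise $C^{k+2,\alpha}$. The exponent is optimal, and the bounds do not involve the distances between the interfaces. Under Dini mean oscillation assumptions we obtain the same modulus of continuity as in the classical estimate for Poisson's equation. We prove analogous results for the adjoint equation and for divergence form systems, where they remove the loss of exponent in the Li--Vogelius and Li--Nirenberg estimates.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\ge2$ and let $h_1\le\dots\le h_M$ be functions on $\R^{n-1}$. Their graphs $\Gamma_1,\dots,\Gamma_M$ cut $\R^n$ into the layers
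$$
\cD_j=\{x=(x',x_n):h_j(x')<x_n<h_{j+1}(x')\},\qquad j=0,\dots,M,
$$
where $h_0=-\infty$ and $h_{M+1}=\infty$. The interfaces may touch on arbitrary sets. This is the local form of a composite with finitely many inclusions: in the setting of \cite{LV,LN,DX}, the interior is covered by balls of a fixed radius in which the subdomains become such layers after a rotation and a dilation (see \cite[Section 2.2]{DX}).

We study strong solutions of
\begin{equation}\label{eq}
Lu:=a^{il}D_{il}u+b^iD_iu+cu=f\quad\text{in }B_1,
\end{equation}
with summation over $i$ and $l$. In $\cD_j$, the functions $a=(a^{il})$, $b$, $c$, $f$ coincide with functions $a_j,b_j,c_j,f_j$ defined on $\R^n$. The matrices $a_j$ are symmetric and satisfy $a_j^{il}\xi_i\xi_l\ge\delta|\xi|^2$ for some $\delta>0$. We ask how regular $u$ is in each layer, uniformly in the distances between the interfaces.

This question was first studied for divergence form problems. For $C^{1,\mu}$ interfaces, uniform piecewise $C^{1,\alpha}$ estimates were obtained by Li and Vogelius \cite{LV} for $\alpha\le\frac{\mu}{n(1+\mu)}$, by Li and Nirenberg \cite{LN} for $\alpha\le\frac{\mu}{2(1+\mu)}$, and by Dong and Xu \cite{DX1} for $\alpha\le\frac{\mu}{1+\mu}$. For $C^{k+1,\mu}$ interfaces with $k\ge1$, Dong and Xu \cite{DX2} proved piecewise $C^{k+1,\min\{1/2,\mu\}}$ estimates; see also Kim \cite{Ki} for higher derivative estimates. Mateu, Orobitg, and Verdera \cite{MOV} reached every $\alpha<\mu$ for planar scalar equations with a symmetric coefficient matrix of determinant one, and named $\alpha=\mu$ as the expected optimal result; see also \cite{ABTV}. Estimates without loss are known for a single interface, and hence with constants that depend on the distances \cite{XB,Zh}.

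For \eqref{eq}, the closest result is that of Dong and Xu \cite{DX}, which improves on Xiong \cite{Xi}. For $C^{1,\mathrm{Dini}}$ interfaces and coefficients of piecewise Dini mean oscillation, they bound $D^2u$ and estimate the modulus of continuity of $D_{xx'}u$ in suitable coordinates. In the H\"older case they obtain piecewise $C^{2,\alpha}$ estimates for $\alpha\le\mu/(1+\mu)$. Here we remove this loss, for derivatives of every order.

The exponent $\mu/(1+\mu)$ has a geometric origin. The proofs in \cite{LV,LN,DX1,DX} compare the medium in a ball of radius $r$ with a laminate, and two $C^{1,\mu}$ interfaces at distance $r$ can make an angle of order $r^{\mu/(1+\mu)}$. We also use Campanato's iteration, in the compactness form of \cite{AL,Ca}. However, we approximate $u$ by one polynomial in each layer, and ask that consecutive polynomials differ approximately by a multiple of $(x_n-h_j(x'))^2$. Thus each interface keeps its own shape. Laminates appear only as blow-up limits, and the rate of convergence to them plays no role. For a single interface, approximation by piecewise linear solutions was used by Zhuge \cite{Zh}.

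Fix a nondecreasing function $\omega>0$ on $(0,1]$ such that $\omega(1)=1$, $\omega(t)/t$ is nonincreasing, and $\int_0^1\omega(t)t^{-1}\,dt<\infty$. Every increasing Dini function is bounded by a multiple of such an $\omega$. Put
$$
\omega^*(r)=\int_0^r\frac{\omega(t)}t\,dt+r\int_r^1\frac{\omega(t)}{t^2}\,dt .
$$
This is the modulus in the classical estimate for Poisson's equation \cite{Bu,Wa}. For a $C^k$ function $g$ on $\R^n$ or $\R^{n-1}$, set
\begin{align*}
\|g\|_{k,\omega}&=\|g\|_{C^k}+\sup_{x,\ 0<r\le1}\frac1{\omega(r)}\fint_{B_r(x)}|D^kg-(D^kg)_{B_r(x)}|,\\
|g|_{k,\omega^*}&=\|g\|_{C^k}+\sup_{0<|x-y|\le1}\frac{|D^kg(x)-D^kg(y)|}{\omega^*(|x-y|)} .
\end{align*}
We write $g\in\cC^{k,\omega}$ if $\|g\|_{k,\omega}<\infty$. For a function $g$ given by pieces $g_j$ in the layers $\cD_j$, we write $\pw g=\max_j\|g_j\|_{k,\omega}$.

\begin{theorem}\label{main}
Let $k\ge0$ be an integer and $p\in(1,\infty)$. Assume that
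\begin{equation}\label{hyp}
\max_j\|h_j\|_{k+1,\omega},\ \pw a,\ \pw b,\ \pw c\le\Lambda,
\end{equation}
and $\pw f<\infty$. If $u\in W^{2,p}(B_1)$ solves \eqref{eq}, then there are $u_0,\dots,u_M\in C^{k+2}(\R^n)$ such that $u=u_j$ in $\cD_j\cap B_{1/2}$ and
\begin{equation}\label{est}
|u_j|_{k+2,\omega^*}\le C\big(\|u\|_{L^p(B_1)}+\pw f\big),
\end{equation}
where $C=C(n,k,M,p,\delta,\Lambda,\omega)$.
\end{theorem}

For $k=0$, this gives $u\in W^{2,\infty}(B_{1/2})$ and the modulus $\omega^*$ for the whole Hessian in each layer. The gradients $Dh_j$ need only have Dini mean oscillation. The H\"older version reads as follows.

\begin{corollary}\label{holder}
Let $k\ge0$, $\alpha\in(0,1)$, and $p\in(1,\infty)$. Assume that the $C^{k+1,\alpha}$ norms of $h_j$ and the $C^{k,\alpha}$ norms of $a_j,b_j,c_j$ are at most $\Lambda$, and that $f_j\in C^{k,\alpha}(\R^n)$.

{\rm(i)} If $u\in W^{2,p}(B_1)$ solves \eqref{eq}, then $u=u_j$ in $\cD_j\cap B_{1/2}$, where
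$$
\|u_j\|_{C^{k+2,\alpha}(\R^n)}\le C\big(\|u\|_{L^p(B_1)}+\max_m\|f_m\|_{C^{k,\alpha}}\big)
$$
and $C=C(n,k,M,p,\delta,\Lambda,\alpha)$.

{\rm(ii)} Assume also that $\|h_1\|_{C^{k+2,\alpha}}\le\Lambda$, and let $G=B_1\cap\{x_n>h_1(x')\}$. If $u\in W^{2,p}(G)$ solves $Lu=f$ in $G$ and vanishes on $\Gamma_1\cap B_1$, then the same conclusion holds for $j\ge1$, with $\|u\|_{L^p(G)}$ on the right. Thus the interfaces may touch the boundary.
\end{corollary}

\begin{remark}
Assuming that the pieces are defined on $\R^n$ costs nothing for piecewise H\"older or Dini continuous data. If $h_j<h_{j+1}$, any $x,y\in\cD_j$ are joined in $\cD_j$ by a path of length at most $C|x-y|$. By Whitney's theorem, such data therefore extend with comparable norms, however thin the layer is. Ellipticity is kept by interpolating with the identity at a fixed distance from $\cD_j$.

For mean oscillations, \cite{DX} uses a weaker normalization, which weights each layer by its volume fraction in the ball. The estimates proved there under that normalization are not contained in Theorem \ref{main}. On the other hand, that normalization cannot give any uniform modulus for the whole Hessian; see Section \ref{sharp}(d).
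\end{remark}

Next we consider the adjoint operator $L^*u=D_{il}(a^{il}u)-D_i(b^iu)+cu$.

\begin{theorem}\label{adj}
Let $k\ge0$ and $p\in(1,\infty)$. Assume \eqref{hyp} and $\pw g<\infty$. If $u\in L^p(B_1)$ is a distributional solution of $L^*u=D_{il}g^{il}$ in $B_1$, then $u=u_j$ a.e.\ in $\cD_j\cap B_{1/2}$, where
$$
|u_j|_{k,\omega^*}\le C\big(\|u\|_{L^p(B_1)}+\pw g\big),\qquad C=C(n,k,M,p,\delta,\Lambda,\omega).
$$
\end{theorem}

\begin{corollary}\label{W21}
Under the assumptions of Theorem \ref{main}, every solution $u\in W^{2,1}(B_1)$ of \eqref{eq} belongs to $W^{2,q}_{\rm loc}(B_1)$ for $1<q<n/(n-1)$. Hence Theorem \ref{main} applies to $u$ in smaller balls.
\end{corollary}

The last result concerns the systems of \cite{LN}, which include linear elasticity.

\begin{theorem}\label{div}
Let $k\ge0$ and let $A^{il}$ be $N\times N$ matrices with pieces $A^{il}_j$. Assume that $\|h_j\|_{k+1,\omega},\pw A\le\Lambda$, that $\pw f<\infty$, and that
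$$
\xi_i\xi_lA_j^{il}z\cdot z\ge\delta|\xi|^2|z|^2,\qquad
\int A^{il}D_l\varphi\cdot D_i\varphi\ge\delta\int|D\varphi|^2
$$
for all $j$, $\xi\in\R^n$, $z\in\R^N$, and $\varphi\in C_0^\infty(B_1;\R^N)$. If $u\in W^{1,2}(B_1;\R^N)$ is a weak solution of $D_i(A^{il}D_lu)=D_if^i$, then $u=u_j$ in $\cD_j\cap B_{1/2}$, where
$$
|u_j|_{k+1,\omega^*}\le C\big(\|u\|_{W^{1,2}(B_1)}+\pw f\big),\qquad C=C(n,N,k,M,\delta,\Lambda,\omega).
$$
In particular, $C^{k+1,\alpha}$ interfaces and piecewise $C^{k,\alpha}$ coefficients and data give uniform piecewise $C^{k+1,\alpha}$ estimates for every $\alpha\in(0,1)$.
\end{theorem}

Section \ref{prelim} collects notation and auxiliary facts. In Section \ref{proof} we show that, for general second-order systems, a $W^{2,p}$ estimate implies \eqref{est}, and we deduce Theorem \ref{main} and Corollary \ref{holder}. Sections \ref{secadj} and \ref{secdiv} reduce the other results to this principle. Section \ref{sharp} shows that the regularity of the interfaces cannot be lowered and that the constants must depend on $M$.

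\section{Preliminaries}\label{prelim}

\subsection{Notation and definitions}
Balls are open, and $B'_r(x')$ denotes a ball in $\R^{n-1}$. For a ball $B$ of radius $r$, we write $\theta B$ for the concentric ball of radius $\theta r$, and
$$
\|g\|_B=\Big(\fint_B|g|^p\Big)^{1/p},\qquad \eta=\eta(r)=r^k\omega(r).
$$
We denote by $\cP_s$ the space of (vector-valued) polynomials of degree at most $s$. For polynomials $P$ of bounded degree we often use
\begin{equation}\label{markov}
r^{|\beta|}\sup_B|D^\beta P|\le C\|P\|_B .
\end{equation}
The function $\omega^*$ is increasing and concave, $\omega^*(0+)=0$, and $r\le\omega(r)\le\omega^*(r)$. The class $\cC^{k,\omega}$ is an algebra.

\begin{lemma}\label{poly}
Let $\|g\|_{m,\omega}\le1$ and let $B$ be a ball of radius $r\le1$. Let $\hat g\in\cP_m$ be such that $D^\beta(g-\hat g)$ has mean zero on $B$ for $|\beta|\le m$. Then $\|\hat g\|_{C^m(B)}\le C$, $\operatorname{osc}_BD^mg\le C\omega^*(r)$, and
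$$
\|D^i(g-\hat g)\|_B\le Cr^{m-i}\omega(r),\qquad 0\le i\le m.
$$
If $m\ge1$, then also $|g-\hat g|\le Cr^m\omega(r)$ and $|D(g-\hat g)|\le C\omega^*(r)$ in $B$.
\end{lemma}

\begin{proof}
The first bound is clear. The second follows by summing mean oscillations over dyadic radii \cite{Sp}. Since $\omega$ is nondecreasing and doubling, the John--Nirenberg inequality gives the third for $i=m$, with any finite exponent. Poincar\'e's inequality gives it for $i<m$, and Morrey's inequality then bounds $|g-\hat g|$. Finally, $D(g-\hat g)$ has mean zero and oscillation at most $C\omega^*(r)$.
\end{proof}

\subsection{Layered operators and their flat limits}
In this section and in Section \ref{sys}, $L$ is a system with $N\times N$ matrix coefficients,
$$
L=L_j:=\sum_{|\beta|\le2}A_j^\beta(x)D^\beta\quad\text{in }\cD_j .
$$
We consider the following conditions.
\begin{itemize}
\item[(H1)] $\|h_j\|_{k+1,\omega}\le\Lambda$ and $\|A_j^\beta\|_{k,\omega}\le\Lambda$.
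\item[(H2)] For all $j$, $x$, and $|\xi|=1$, the matrix $\sum_{|\beta|=2}A_j^\beta(x)\xi^\beta$ has an inverse of norm at most $\Lambda$.
\item[(H3)] $\|D^2v\|_{L^p}\le\Lambda(\|Lv\|_{L^p}+\|v\|_{L^p})$ for all $v\in C_0^\infty(B_1)$.
\end{itemize}
A constant is \emph{structural} if it depends only on $n,N,k,M,p,\Lambda,\omega$. Constants $C$ are structural unless we say otherwise. By the usual cut-off and interpolation argument (see the proof of \cite[Theorem 9.11]{GT}), (H3) implies
\begin{equation}\label{cacc}
\|D^2v\|_{\frac12B}\le C\big(\|Lv\|_B+r^{-2}\|v\|_B\big)
\end{equation}
for all balls $B\subset B_1$ of radius $r$ and all $v\in W^{2,p}(B)$.

Put $\rho_j(x)=x_n-h_j(x')$ and $F_j=\{h_j(x')\le x_n\le h_{j+1}(x')\}$. For a ball $B$ of radius $r$, let
$$
I(B)=\{j:F_j\cap B\ne\emptyset\},\qquad J(B)=\{j:\Gamma_j\cap B\neq\emptyset\}.
$$
Since $\rho_1\ge\dots\ge\rho_M$, these sets have the form
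\begin{equation}\label{IJ}
I=\{j_0,\dots,j_1\},\qquad J=\{j_0+1,\dots,j_1\}.
\end{equation}
They shrink with $B$, and $|\rho_j|\le Cr$ in $B$ for $j\in J(B)$. Note that $I(B)$ also counts layers that are thin or empty.

A \emph{flat operator} $\bar L$ is given by the following data:
\begin{itemize}
\item sets $I,J$ as in \eqref{IJ};
\item a linear function $\ell$ with $D_n\ell=1$ and $|D\ell|\le C$;
\item numbers $t_{j_0+1}\le\dots\le t_{j_1}$ with $|t_j|\le C$;
\item operators $\bar L_j=\sum_{|\beta|=2}\bar A_j^\beta D^\beta$, $j\in I$, with constant coefficients that are bounded by $\Lambda$ and satisfy (H2).
\end{itemize}
We set $t_{j_0}=-\infty$, $t_{j_1+1}=\infty$, $\ell_j=\ell-t_j$, and $\bar L=\bar L_j$ in the strip $\Omega_j=\{t_j<\ell<t_{j+1}\}$. Some strips may be empty.

\begin{lemma}\label{flat}
Take a sequence of layered operators satisfying {\rm(H1)} and {\rm(H2)} with fixed constants, and balls $B^\nu=B_{r_\nu}(x_\nu)$ with $r_\nu\to0$. Define
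$$
\rho_j^\nu(y)=r_\nu^{-1}\rho_j(x_\nu+r_\nu y),\qquad
L_j^\nu=\sum_\beta r_\nu^{2-|\beta|}A_j^\beta(x_\nu+r_\nu y)D^\beta .
$$
Along a subsequence, $I(B^\nu)=I$ is fixed and there is a flat operator $\bar L$ with the following properties in $B_1$. For $j\in J$, $\rho_j^\nu\to\ell_j$ uniformly. For $j\in I$, the coefficients of $L_j^\nu$ converge uniformly to those of $\bar L_j$, and the indicator function of the rescaled $j$th layer converges a.e.\ to $\chi_{\Omega_j}$. If moreover {\rm(H3)} holds along the sequence and $B^\nu\subset B_1$, then $\bar L$ satisfies {\rm(H3)}, and hence \eqref{cacc}.
\end{lemma}

\begin{proof}
By Lemma \ref{poly}, the functions $A_j^\beta$ and $D\rho_j$ are bounded and equicontinuous. Also $|\rho_j^\nu(0)|\le C$ for $j\in J$. Thus, along a subsequence, the coefficients converge to constants, and $\rho_j^\nu$ converges locally uniformly in $\R^n$ to an affine function $\ell_j$ with $D_n\ell_j=1$. The $\ell_j$ are ordered on all of $\R^n$, so they differ by constants. The indicator functions converge off the hyperplanes $\{\ell_j=0\}$. For the last claim, apply (H3) to $v((x-x_\nu)/r_\nu)$ with $v\in C_0^\infty(B_1)$ and use dominated convergence.
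\end{proof}

\subsection{Auxiliary lemmas}
We first quote the $L^p$ theory for scalar equations from \cite[Theorem 2.5]{Do}; see also \cite[Lemmas 2.6 and 2.7]{DX}.

\begin{lemma}\label{dong}
Let $q\in(1,\infty)$. Let $L$ be a scalar operator as in \eqref{eq} on $\R^n$, with measurable coefficients bounded by $\Lambda$ and ellipticity constant $\delta$. There is $\gamma_0(n,q,\delta,\Lambda)>0$ with the following property. Suppose that for every ball $B$ of radius at most $r_*$ there are a unit vector $e$ and a symmetric matrix function $\bar a$ of one variable, with the same bounds as $a$, such that
$$
\fint_B|a(x)-\bar a(e\cdot x)|\,dx\le\gamma_0 .
$$
Then, for some $\lambda>0$, the map $L-\lambda:W^{2,q}(\R^n)\to L^q(\R^n)$ is invertible. Both $\lambda$ and the norm of the inverse are bounded in terms of $n,q,\delta,\Lambda,r_*$.
\end{lemma}

\begin{lemma}\label{alg}
Let $\bar L_j$ be a piece of a flat operator and $\tilde\ell=\ell-t$ with $|t|\le C$. Then $q\mapsto\bar L_j(\tilde\ell^2q)$ is a bijection of $\cP_{k+1}$, and its inverse is bounded by a structural constant.
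\end{lemma}

\begin{proof}
Let $q\ne0$, and write $q=\tilde\ell^mq_*$ with $q_*$ not identically zero on $\{\tilde\ell=0\}$. Then
$$
\bar L_j(\tilde\ell^2q)=(m+2)(m+1)\,\tilde\ell^m\sum_{|\beta|=2}\bar A_j^\beta(D\ell)^\beta q_*+\tilde\ell^{m+1}Q
$$
for a polynomial $Q$. This is nonzero by (H2). So the map is injective, hence bijective. The bound is uniform because the parameters range over a compact set.
\end{proof}

The next lemma is a Taylor expansion for laminates. Its first step is the tangential smoothness familiar from \cite{CKV,LN}.

\begin{lemma}\label{taylor}
Let $\bar L$ be a flat operator satisfying {\rm(H3)}. Let $v\in W^{2,p}(B_{1/2})$ satisfy $\bar Lv=0$. There are $T_j\in\cP_{k+3}$ $(j\in I)$ and $\tau_j\in\cP_{k+1}$ $(j\in J)$ such that
\begin{equation}\label{flatarray}
\bar L_jT_j=0,\qquad T_j-T_{j-1}=\ell_j^2\tau_j,
\end{equation}
and $T=\sum_{j\in I}T_j\chi_{\Omega_j}$ satisfies $|v-T|\le C|y|^{k+4}\|v\|_{B_{1/2}}$ a.e.\ in $B_{\theta_0}$. Here $C$ and $\theta_0>0$ are structural.
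\end{lemma}

\begin{proof}
Let $\|v\|_{B_{1/2}}\le1$. Using $(y',\ell(y))$ as coordinates, we may assume $\ell=y_n$ and work in a cube $Q$ of structural size centered at $0$. Difference quotients in $y'$ and \eqref{cacc} bound every $y'$-derivative of $v$ in $W^{2,p}(Q)$. Recall the elementary inequality
$$
\sup_Q|g|\le C\sum_{\sigma\in\{0,1\}^n}\|D^\sigma g\|_{L^1(Q)}.
$$
It shows that $D^\sigma v$ is bounded in $Q$ whenever $\sigma_n\le1$. By (H2), the equation can be solved for $D_{nn}v$, so the same holds when $\sigma_n=2$. Hence $D^\sigma v$ is Lipschitz for $\sigma_n\le1$, with structural bounds for each $\sigma$.

Let $\phi_0$ and $\phi_1$ be the Taylor polynomials at $0$ of $v(\cdot,0)$ and $D_nv(\cdot,0)$, of degrees $k+3$ and $k+2$. Choose $m\in I$ with $t_m\le0\le t_{m+1}$. By Lemma \ref{alg}, there is $q\in\cP_{k+1}$ such that $T_m=\phi_0+y_n\phi_1+y_n^2q$ solves $\bar L_mT_m=0$. The same lemma determines the other $T_j$ and the $\tau_j$ from \eqref{flatarray}, one interface at a time and with structural bounds. Almost everywhere,
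$$
T=T_m+\sum_{j\in J,\,j>m}(\ell_j)_+^2\tau_j-\sum_{j\in J,\,j\le m}(\ell_j)_-^2\tau_j .
$$
So $T\in W^{2,\infty}(Q)$, $\bar LT=0$, and $(T,D_nT)=(\phi_0,\phi_1)$ on $\{y_n=0\}$.

Put $z=v-T$ and $Z_s=\sum_{|\sigma|=s,\ \sigma_n\le1}|D^\sigma z|$. Then $Z_s(0)=0$ for $s\le k+3$, and $Z_{k+4}\le C$. The functions $Z_s$ are Lipschitz. Using $\bar Lz=0$ to eliminate $D_{nn}z$, we find $|DZ_s|\le CZ_{s+1}$ a.e. Therefore
$$
\sup_{B_t}Z_s\le Ct\sup_{B_t}Z_{s+1},\qquad s\le k+3,
$$
and $|z|=Z_0\le C|y|^{k+4}$.
\end{proof}

When $k=0$, the function $(\rho_j)_+^2$ need not have two derivatives. We replace $\rho_j$ by a regularized distance in the sense of Lieberman \cite{Li}. For $B=B_r(x_0)$, let $\hat h_j\in\cP_{k+1}$ be given by Lemma \ref{poly} on $B'_{2r}(x_0')$, and put $\hat\rho_j=x_n-\hat h_j(x')$. For $j\in J(B)$ we have
\begin{equation}\label{rhohat}
|\rho_j^2-\hat\rho_j^2|\le Cr^2\eta\quad\text{in }B .
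\end{equation}

\begin{lemma}\label{dist}
If $r$ is less than a structural constant and $j\in J(B)$, there is $d_j\in C^1(B)$ with the same sign as $\rho_j$ such that $(d_j)_+^2\in W^{2,\infty}(B)$ and
$$
\sum_{i=0}^2r^{i-2}\big\|\chi_{\{\rho_j>0\}}D^i(d_j^2-\hat\rho_j^2)\big\|_B\le C\eta .
$$
\end{lemma}

\begin{proof}
We drop the index $j$ and put $e=h-\hat h$. On $B'_{2r}(x_0')$ we have $|e|\le Cr\eta$ and $|De|\le C\omega^*(r)\le1/2$, and the $L^p$ mean of $De$ is at most $C\eta$. Choose $C_0\ge1$ with $\sup_B|\hat\rho|+\sup|e|\le C_0r$. Take $\varphi\in C_0^\infty(B'_{1/(2C_0)})$ with $\varphi\ge0$ and $\int\varphi=1$, and set
$$
\psi(x',t)=\int e(x'+ty')\varphi(y')\,dy',\qquad x'\in B_r'(x_0'),\ |t|\le2C_0r.
$$
Since $|\psi_t|\le1/2$, the equation
\begin{equation}\label{defd}
d+\psi(x',d)=\hat\rho(x)
\end{equation}
defines $d\in C^1(B)$, which is smooth where $d\ne0$. We have $|d|\le Cr$ and $|Dd|\le C$. The sign of $d$ is that of $\hat\rho-\psi(x',0)=\rho$.

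Let $\cM(x')\le1/2$ be the Hardy--Littlewood maximal function of $|De|\chi_{B'_{2r}(x_0')}$. The first derivatives of $\psi$ are convolutions of $De$ with smooth kernels at scale $|t|$. Hence $|D\psi|+|t||D^2\psi|\le C\cM(x')$ for $t\neq0$. Differentiating \eqref{defd} twice gives
$$
(1+\psi_t)D^2(d-\hat\rho)=-\psi_tD^2\hat\rho+O(|D^2\psi|).
$$
Since $|D^2\hat\rho|\le C$, we obtain in $\{d>0\}$
$$
|d-\hat\rho|\le Cr\eta,\qquad |D(d-\hat\rho)|+d\,|D^2(d-\hat\rho)|\le C\cM .
$$
It follows that $r^{i-2}|D^i(d^2-\hat\rho^2)|\le C(\eta+\cM)$ there, for $i=0,1,2$. In particular, the continuous function $D(d_+^2)=2d_+Dd$ is Lipschitz. The maximal theorem gives $\|\cM\|_B\le C\eta$, and the estimate follows.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{holder}}\label{proof}

\subsection{An estimate for systems}\label{sys}
All our results follow from the next theorem.

\begin{theorem}\label{general}
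Assume {\rm(H1)--(H3)} and $\pw f<\infty$. If $u\in W^{2,p}(B_{3/4};\R^N)$ solves $Lu=f$ in $B_{3/4}$, then $u=u_j$ in $\cD_j\cap B_{1/2}$, where
$$
|u_j|_{k+2,\omega^*}\le CK,\qquad K=\|u\|_{L^p(B_{3/4})}+\pw f,
$$
and $C$ is structural.
\end{theorem}

An \emph{array} is a collection $\bp=(P_0,\dots,P_M;q_1,\dots,q_M)$ with $P_j\in\cP_{k+3}$ and $q_j\in\cP_{k+1}$. Entries that we do not specify are zero. We write $\pi\bp=\sum_jP_j\chi_{\cD_j}$. For a ball $B$ of radius $r\le1$, define the residual and the excess by
\begin{align*}
\cR(f,\bp;B)&=\sum_{j\in I(B)}\|L_jP_j-f_j\|_B+r^{-2}\sum_{j\in J(B)}\|P_j-P_{j-1}-\rho_j^2q_j\|_B,\\
\cE(u,f,\bp;B)&=r^{-2}\|u-\pi\bp\|_B+\cR(f,\bp;B).
\end{align*}
Each term of $\cR$ is measured on the whole ball, not only in the corresponding layer. This is what gives control in thin layers. We also use two measures of the size of an array:
\begin{align*}
\|\bp\|_B&=r^{-2}\sum_{j\in I(B)}\|P_j\|_B+\sum_{j\in J(B)}\|q_j\|_B,\\
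|\bp|_B&=\sum_{j\in I(B)}\|P_j\|_{C^{k+2}(B)}+\sum_{j\in J(B)}\|q_j\|_{C^k(B)}.
\end{align*}
By \eqref{markov},
\begin{equation}\label{sizes}
|\bp|_B\le Cr^{-k}\|\bp\|_B .
\end{equation}
The excess is a seminorm in $(u,f,\bp)$. If $\tilde B\subset B$ has radius at least $\theta r$, then
\begin{equation}\label{mono}
\cR(\cdot\,;\tilde B)\le C_\theta\cR(\cdot\,;B),\qquad
\cE(\cdot\,;\tilde B)\le C_\theta\cE(\cdot\,;B),\qquad
|\bp|_{\tilde B}\le|\bp|_B .
\end{equation}
When we rescale as in Lemma \ref{flat}, we multiply $u$ and the $P_j$ by $r^{-2}$, and leave the amplitudes of $f_j$ and $q_j$ unchanged. Then $\cR$, $\cE$, and $\|\bp\|_B$ become the same expressions on the unit ball.

In the next three lemmas, $B=B_r(x_0)$ and $r\le r_1$ for a small structural constant $r_1$.

\begin{lemma}\label{stab}
For every array, $\|\bp\|_B\le C\cE(0,0,\bp;B)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of operators, balls, and arrays with $r_\nu\to0$, $\|\bp^\nu\|_{B^\nu}=1$, and $\cE(0,0,\bp^\nu;B^\nu)\to0$. Rescale and use Lemma \ref{flat}. In the limit we obtain polynomials $P_j$ $(j\in I)$ and $q_j$ $(j\in J)$, not all zero, with
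$$
\bar L_jP_j=0,\qquad P_j-P_{j-1}=\ell_j^2q_j,\qquad P_j=0\ \text{ in }\Omega_j\cap B_1 .
$$
Some $\Omega_j\cap B_1$ is nonempty, so some $P_j$ vanishes identically. If one of $P_{j-1},P_j$ vanishes, the other equals $\pm\ell_j^2q_j$, and Lemma \ref{alg} gives $q_j=0$. Hence all the polynomials vanish, a contradiction.
\end{proof}

\begin{lemma}\label{res}
For every array there are $R_j\in\cP_{k+1}$ $(j\in I(B))$ and $S_j\in\cP_{k+3}$ $(j\in J(B))$ such that
$$
\|L_jP_j-f_j-R_j\|_B,\quad r^{-2}\|P_j-P_{j-1}-\rho_j^2q_j-S_j\|_B\ \le\ C\eta\Theta,
$$
where $\Theta=\pw f+|\bp|_B$.
\end{lemma}

\begin{proof}
Replace $A_j^\beta$, $f_j$, and $\rho_j$ by $\hat A_j^\beta$, $\hat f_j$, and $\hat\rho_j$. By Lemma \ref{poly} and \eqref{rhohat}, this causes an error of at most $C\eta\Theta$. The two expressions become polynomials of bounded degree. Their Taylor coefficients at $x_0$ are at most $C\Theta/r$, because this is true of $P_j$ and $q_j$ by \eqref{markov}. Now discard the terms of degree at least $k+2$ in the first, and of degree at least $k+4$ in the second. The further error is at most $Cr^{k+1}\Theta\le C\eta\Theta$.
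\end{proof}

\begin{lemma}\label{glue}
For every array there is $w\in W^{2,\infty}(B)$ such that
$$
r^{-2}\|w-\pi\bp\|_B+\|Lw-f\|_B\le C\big(\cR(f,\bp;B)+\eta|\bp|_B\big).
$$
\end{lemma}

\begin{proof}
Put $X=\cR(f,\bp;B)+\eta|\bp|_B$. With $j_0=\min I(B)$ and $d_m$ from Lemma \ref{dist}, define
$$
w=P_{j_0}+\sum_{m\in J(B)}(d_m)_+^2q_m .
$$
In $\cD_j\cap B$ we have
$$
w-P_j=\sum_{j_0<m\le j}(d_m^2-\hat\rho_m^2)q_m-\sum_{j_0<m\le j}\big(P_m-P_{m-1}-\hat\rho_m^2q_m\big).
$$
The terms of the second sum are polynomials of bounded degree, and by \eqref{rhohat} their norms $\|\cdot\|_B$ are at most $Cr^2X$. So \eqref{markov} bounds their derivatives. For the first sum we use Lemma \ref{dist} and $r^i|D^iq_m|\le C|\bp|_B$. Altogether,
$$
\sum_{i=0}^2r^{i-2}\|\chi_{\cD_j}D^i(w-P_j)\|_B\le CX .
$$
Since $Lw-f=L_j(w-P_j)+(L_jP_j-f_j)$ in $\cD_j$, the lemma follows.
\end{proof}

The next lemma is the main step.

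\begin{lemma}\label{decay}
There are structural constants $\theta\in(0,1/4)$, $r_2>0$, and $C_1$ with the following property. Let $B\subset B_1$ have radius $r\le r_2$, and let $u\in W^{2,p}(B)$ solve $Lu=f$. Then for every array $\bp$ there is an array $\bp'$ such that
$$
\cE(u,f,\bp';\theta B)\le\theta^{k+3/2}\cE(u,f,\bp;B)+C_1\eta(r)\big(\pw f+|\bp|_B\big).
$$
\end{lemma}

\begin{proof}
We fix $\theta$ at the end; the constants $C$ below do not depend on it. Suppose that for each integer $\nu$ the claim fails with $r_2=1/\nu$ and $C_1=\nu$. We mostly omit the index $\nu$. Taking $\bp'=\bp$ in the failed inequality and using \eqref{mono}, we see that
$$
\nu\eta\big(\pw f+|\bp|_B\big)<C_\theta\,\cE(u,f,\bp;B).
$$
We may therefore normalize so that
\begin{equation}\label{contra}
\cE(u,f,\bp;B)=1,\qquad \eta\big(\pw f+|\bp|_B\big)\to0,\qquad \inf_{\bp'}\cE(u,f,\bp';\theta B)\ge\theta^{k+3/2}.
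\end{equation}
Rescale to the unit ball and pass to a flat limit $\bar L$ by Lemma \ref{flat}. In the rest of the proof, functions and arrays are written in the rescaled variables.

\emph{Step 1: removing the residual.} By Lemma \ref{res} and \eqref{contra}, along a subsequence
$$
L_j^\nu P_j-f_j\to R_j\in\cP_{k+1},\qquad P_j-P_{j-1}-(\rho_j^\nu)^2q_j\to S_j\in\cP_{k+3}
$$
in $L^p(B_1)$, where $\|R_j\|_{B_1},\|S_j\|_{B_1}\le1$. We choose a fixed array $\bs=(Q_j;s_j)$, of size at most $C$, such that
$$
\bar L_jQ_j=-R_j\quad(j\in I),\qquad Q_j=Q_{j-1}-S_j+\ell_j^2s_j\quad(j\in J).
$$
This is possible by Lemma \ref{alg}: take $Q_{j_0}$ of the form $\ell^2q$, and then solve successively for $s_j$. By construction,
\begin{equation}\label{small}
\cR(f,\bp+\bs;B)\to0 .
\end{equation}

\emph{Step 2: passing to the limit.} Apply Lemma \ref{glue} to $\bp+\bs$. In the original variables, \eqref{sizes} gives $\eta|\bs|_B\le C\omega(r)\to0$. By \eqref{contra} and \eqref{small}, we obtain functions $w$ with
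$$
\|w-\pi(\bp+\bs)\|_{B_1}+\|L^\nu w-f\|_{B_1}\to0 .
$$
Thus $v^\nu=u-w$ satisfies $\limsup\|v^\nu\|_{B_1}\le C$ and $\|L^\nu v^\nu\|_{B_1}\to0$. By \eqref{cacc}, a subsequence converges to some $v$, weakly in $W^{2,p}(B_{1/2})$ and strongly in $L^p(B_{1/2})$. The coefficients of $L^\nu$ converge boundedly a.e. Hence $\bar Lv=0$ in $B_{1/2}$, and $\|v\|_{B_{1/2}}\le C$.

\emph{Step 3: the new array.} Let $\bt=(T_j;\tau_j)$ and $T$ be given by Lemma \ref{taylor} for $v$, and put $\bp'=\bp+\bs+\bt$. By \eqref{flatarray} and \eqref{small}, $\cR(f,\bp';B)\to0$. By \eqref{mono}, also $\cR(f,\bp';\theta B)\to0$. Moreover $u-\pi\bp'\to v-T$ in $L^p(B_{1/2})$. For $\theta\le\theta_0$, we conclude that
$$
\lim_{\nu\to\infty}\cE(u,f,\bp';\theta B)=\theta^{-2}\|v-T\|_{B_\theta}\le C\theta^{k+2}.
$$
If $\theta<\min\{\theta_0,1/4\}$ is chosen with $C\theta^{1/2}<1$, this contradicts \eqref{contra}.
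\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\varrho_i=\theta^i\min\{r_1,r_2,1/4\}$ for $i\ge0$.

\emph{Step 1: iteration at a point.} Fix $x\in\overline B_{1/2}$ and write $B^i=B_{\varrho_i}(x)$. Starting from $\bp^0=0$, let $\bp^{i+1}$ be obtained from $\bp^i$ by Lemma \ref{decay} on $B^i$. Put
$$
e_i=\varrho_i^{-k}\cE(u,f,\bp^i;B^i),\qquad\Theta_i=\pw f+|\bp^i|_{B^i}.
$$
Then $e_0+\Theta_0\le CK$ and
\begin{equation}\label{rec}
e_{i+1}\le\theta^{3/2}e_i+C\omega(\varrho_i)\Theta_i .
\end{equation}
By Lemma \ref{stab}, the triangle inequality for $\cE$, and \eqref{mono},
\begin{equation}\label{incr}
\|\bp^{i+1}-\bp^i\|_{B^{i+1}}\le C\varrho_i^k(e_i+e_{i+1}).
\end{equation}
With \eqref{sizes} and \eqref{mono}, this gives $\Theta_{i+1}\le\Theta_i+C(e_i+e_{i+1})$. Summing this inequality and \eqref{rec}, we get
$$
\Theta_{m+1}\le\Theta_0+C\sum_{i\le m+1}e_i\le CK+C\sum_{i\le m}\omega(\varrho_i)\Theta_i .
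$$
Since $\sum_i\omega(\varrho_i)\le C$, the discrete Gr\"onwall inequality yields $\Theta_m\le CK$ for all $m$. As $\omega(\varrho_i)\le\theta^{-1}\omega(\varrho_{i+1})$, \eqref{rec} now gives
$$
\frac{e_{i+1}}{\omega(\varrho_{i+1})}\le\theta^{1/2}\frac{e_i}{\omega(\varrho_i)}+CK.
$$
Writing $\bp^i_x$ for $\bp^i$, we have proved that
\begin{equation}\label{camp}
\cE\big(u,f,\bp^i_x;B_{\varrho_i}(x)\big)\le CK\varrho_i^k\omega(\varrho_i),\qquad i\ge0 .
\end{equation}

\emph{Step 2: the limiting polynomials.} Fix $j$ and let $x\in F:=F_j\cap\overline B_{1/2}$. Then $j\in I(B)$ for every ball $B$ containing $x$. Let $P^i_x$ be the entry $P_j$ of $\bp_x^i$. By \eqref{incr}, \eqref{camp}, and \eqref{markov},
$$
|D^\beta(P_x^{i+1}-P_x^i)(x)|\le CK\varrho_i^{k+2-|\beta|}\omega(\varrho_i),\qquad|\beta|\le k+3 .
$$
Hence there is $U_x\in\cP_{k+2}$ with $D^\beta U_x(x)=\lim_iD^\beta P_x^i(x)$ and $|D^\beta U_x(x)|\le CK$ for $|\beta|\le k+2$. We sum the increments over $m\ge i$ for $|\beta|\le k+2$, and over $m<i$ for $|\beta|=k+3$. This gives
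\begin{equation}\label{UP}
\begin{split}
\sup_{B_{\varrho_i}(x)}|U_x-P_x^i|&\le CK\varrho_i^{k+2}\Big(\sum_{m\ge i}\omega(\varrho_m)+\varrho_i\sum_{m<i}\frac{\omega(\varrho_m)}{\varrho_m}\Big)\\
&\le CK\varrho_i^{k+2}\omega^*(\varrho_i).
\end{split}
\end{equation}

\emph{Step 3: comparing two points.} Let $x,y\in F$ with $\varrho_{i+1}<2|x-y|\le\varrho_i$. The ball $B=B_{\varrho_i/2}(x)$ lies in $B_{\varrho_i}(x)\cap B_{\varrho_i}(y)$, and $j\in I(B)$. By Lemma \ref{stab}, \eqref{mono}, and \eqref{camp},
$$
\|P_x^i-P_y^i\|_B\le C\varrho_i^2\,\cE(0,0,\bp_x^i-\bp_y^i;B)\le CK\varrho_i^{k+2}\omega(\varrho_i).
$$
Together with \eqref{UP} and \eqref{markov}, this yields
$$
|D^\beta(U_x-U_y)(x)|\le CK|x-y|^{k+2-|\beta|}\omega^*(|x-y|),\qquad|\beta|\le k+2 .
$$
For $2|x-y|>\varrho_0$, the same inequality follows from the bounds on $U_x$ and $U_y$.

These are the hypotheses of Whitney's extension theorem with the concave modulus $\omega^*$ (see \cite{Gl} or \cite[Chapter VI]{St}). So there is $u_j\in C^{k+2}(\R^n)$ with $|u_j|_{k+2,\omega^*}\le CK$ whose Taylor polynomial at each $x\in F$ is $U_x$. If $x\in\cD_j\cap B_{1/2}$ is a Lebesgue point of $u$, then \eqref{camp} and \eqref{UP} give $\|u-U_x\|_{B_{\varrho_i}(x)}\to0$. Hence $u(x)=U_x(x)=u_j(x)$.
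\end{proof}

\subsection{Proof of Theorem \ref{main}}
Conditions (H1) and (H2) are clear, after enlarging $\Lambda$. We claim that, for each $q\in(1,\infty)$, the hypothesis of Lemma \ref{dong} holds with $r_*=r_*(n,k,M,q,\delta,\Lambda,\omega)$. If not, it fails for a sequence of operators and balls with radii tending to zero. By the first part of Lemma \ref{flat}, which does not use (H3), the rescaled matrices $a$ subconverge in $L^1(B_1)$ to a function of $\ell(y)$ with the same bounds. This is a contradiction. Thus
\begin{equation}\label{iso}
L-\lambda:W^{2,q}(\R^n)\to L^q(\R^n)\quad\text{is invertible},
\end{equation}
with $\lambda$ and the norm of the inverse bounded in terms of $n,k,M,q,\delta,\Lambda,\omega$. Taking $q=p$ gives (H3), and Theorem \ref{general} applies. \qed

\subsection{Proof of Corollary \ref{holder}}
For (i), take $\omega(t)=t^\alpha$, so that $\omega^*(r)\le r^\alpha/(\alpha(1-\alpha))$.

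For (ii), use the coordinates $y=(x',x_n-h_1(x'))$ near a point of $\Gamma_1$. The transformed equation is uniformly elliptic with piecewise $C^{k,\alpha}$ coefficients. Its interfaces are the graphs of $\tilde h_j=h_j-h_1\ge0$. The odd extension of $u$ across $\{y_n=0\}$ is in $W^{2,p}$. It solves an equation of the same type, with reflected coefficients and with the $2M-1$ ordered interfaces
$$
-\tilde h_M\le\dots\le-\tilde h_2\le0\le\tilde h_2\le\dots\le\tilde h_M .
$$
After a dilation, (i) gives the estimate in a neighborhood of fixed size of the point. Away from $\Gamma_1$, (i) applies directly. A partition of unity joins the local extensions. \qed

\section{Proofs of Theorem \ref{adj} and Corollary \ref{W21}}\label{secadj}

In this section and the next, Newtonian potentials turn the equation into a non-divergence form system. This is in the spirit of the singular integral formulation used in \cite{MOV}.

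\begin{proof}[Proof of Theorem \ref{adj}]
For vector functions $V=(V^{il},V^i,V^0)$, put
$$
\sD V=D_{il}V^{il}+D_iV^i+V^0,\qquad\sL V=\Delta V+\kappa\,\sD V,
$$
where $\kappa=(a^{il}-\delta^{il},-b^i,c)$. Then $\sD(\kappa z)=L^*z-\Delta z$ for scalar $z$, and so
\begin{equation}\label{inter}
\sD\sL V=L^*\sD V.
\end{equation}

We check that $\sL$ satisfies (H1)--(H3). Condition (H1) is clear. For $|\xi|=1$, the principal symbol of the $j$th piece sends $V$ to $W=V+\kappa_j\,\xi_i\xi_lV^{il}$. Then
$$
\xi_i\xi_lW^{il}=(a_j\xi\cdot\xi)\,\xi_i\xi_lV^{il}.
$$
This determines $\xi_i\xi_lV^{il}$, and then $V$, so (H2) holds.

For (H3), let $V\in C_0^\infty(B_1)$ and $z=\sD V$. Given $\psi\in L^{p'}(\R^n)$, solve $(L-\lambda)\phi=\psi$ by \eqref{iso} with $q=p'$. By \eqref{inter},
$$
\int z\psi=\int(\sL V-\lambda V)\cdot(D_{il}\phi,-D_i\phi,\phi).
$$
Hence $\|z\|_{L^p}\le C(\|\sL V\|_{L^p}+\|V\|_{L^p})$. As $\Delta V=\sL V-\kappa z$, the Calder\'on--Zygmund estimate gives (H3).

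Now put $\mathsf g=(g^{il},0,0)$, and let $V$ be the Newtonian potential of $(\mathsf g-\kappa u)\chi_{B_1}$. In $B_1$ we have $\Delta\sD V=\sD\mathsf g-L^*u+\Delta u=\Delta u$. So $H=u-\sD V$ is harmonic, and
$$
\sL V=\mathsf g-\kappa H\ \text{ in }B_1,\qquad
\|V\|_{W^{2,p}(B_1)}+\|H\|_{L^p(B_1)}\le C\big(\|u\|_{L^p(B_1)}+\pw g\big).
$$
Take $\zeta\in C_0^\infty(B_1)$ with $\zeta=1$ in $B_{3/4}$. All derivatives of $\zeta H$ are bounded by multiples of $\|H\|_{L^p(B_1)}$. Thus Theorem \ref{general} applies to $V$ with right-hand side $\mathsf g-\kappa\zeta H$, and gives pieces $V_j$. The functions $u_j=\sD V_j+\zeta H$ are as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{W21}]
We follow the duality argument of \cite[Section 5]{DX}. Let $\zeta\in C_0^\infty(B_1)$. By the Sobolev embedding, $(L-\lambda)(\zeta u)\in L^q$. Given smooth compactly supported $\varphi^{il}$, \eqref{iso} provides $v\in L^{q'}(\R^n)$ with $\|v\|_{L^{q'}}\le C\|\varphi\|_{L^{q'}}$ and
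$$
\int v\,(L-\lambda)w=\int\varphi^{il}D_{il}w\qquad\text{for all }w\in W^{2,q}(\R^n).
$$
By Theorem \ref{adj}, applied to $L-\lambda$ in translates of $B_1$, $v$ is locally bounded. So the identity extends by density to $w=\zeta u\in W^{2,1}$. It follows that
$$
\Big|\int\varphi^{il}D_{il}(\zeta u)\Big|\le C\|\varphi\|_{L^{q'}}\|(L-\lambda)(\zeta u)\|_{L^q},
$$
and therefore $D^2(\zeta u)\in L^q$.
\end{proof}

\section{Proof of Theorem \ref{div}}\label{secdiv}

For $V=(V^1,\dots,V^n)$ with $V^i$ valued in $\R^N$, put $\Div V=D_iV^i$ and
$$
(\sL V)^i=\Delta V^i+\kappa^{il}D_l\Div V,\qquad\kappa^{il}=A^{il}-\delta^{il}\,\mathrm{Id}.
$$
Condition (H1) is clear. If the principal symbol of the $j$th piece at a unit vector $\xi$ sends $V$ to $W$, then $\xi_iW^i=\xi_i\xi_lA_j^{il}(\xi_mV^m)$. This determines $\xi_mV^m$, and then $V$, so (H2) holds.

For $V\in C_0^\infty(B_1)$, the function $z=\Div V$ satisfies $D_i(A^{il}D_lz)=\Div\sL V$. Coercivity gives $\|Dz\|_{L^2}\le C\|\sL V\|_{L^2}$. Hence
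$$
\|D^2V\|_{L^2}=\|\Delta V\|_{L^2}\le C\|\sL V\|_{L^2},
$$
which is (H3) with $p=2$.

Let $V^i$ be the Newtonian potential of $(f^i-\kappa^{il}D_lu)\chi_{B_1}$. Then $\Delta\Div V=\Delta u$ in $B_1$. So $H=u-\Div V$ is harmonic, and
$$
(\sL V)^i=f^i-\kappa^{il}D_lH,\qquad
\|V\|_{W^{2,2}(B_1)}+\|H\|_{L^2(B_1)}\le C\big(\|u\|_{W^{1,2}(B_1)}+\pw f\big).
$$
As in Section \ref{secadj}, we apply Theorem \ref{general} with $\zeta H$ in place of $H$, and take $u_j=\Div V_j+\zeta H$. \qed

\section{Sharpness}\label{sharp}

All the examples concern Poisson's equation. We write $\mathcal Ng$ for the Newtonian potential of $g$.

\medskip
\noindent\textbf{(a) The exponent is optimal.}
Let $M=1$, $h_1\in C^1$, and $\Delta u=\chi_{\cD_1}$. Suppose that $u=u_j$ in $\cD_j\cap B_{1/2}$, with $u_0,u_1\in C^{k+2,\alpha}$. On $\Gamma_1\cap B_{1/2}$, the function $w=u_1-u_0$ satisfies $Dw=0$ and $\Delta w=1$. Hence
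\begin{equation}\label{jump}
D^2w=\mathbf n\otimes\mathbf n
\end{equation}
there, where $\mathbf n$ is the unit normal. In particular $D_{nn}w\ne0$, so $\Gamma_1$ is locally a regular level set of $D_nw\in C^{k+1,\alpha}$. The conclusion of Corollary \ref{holder} therefore forces the interface to be $C^{k+1,\alpha}$.

\medskip
\noindent\textbf{(b) The Dini condition on the interfaces is needed.}
Let $\omega$ be a concave modulus with $\omega(0+)=0$ that is not Dini. Take $n=2$, $h_1=0$, and $h_2(t)=\int_0^{|t|}\omega$ for $|t|\le1$. Then $h_2'$ has modulus $2\omega$, and $h_2(t)\ge|t|\omega(|t|)/2$. For $u=\mathcal N\chi_{\cD_1\cap B_1}$ and small $s>0$,
$$
D_{22}u(0,-s)=\frac1{2\pi}\int_{\cD_1\cap B_1}\frac{y_1^2-(y_2+s)^2}{(y_1^2+(y_2+s)^2)^2}\,dy .
$$
Choose $t_0\in(0,1/2)$ with $\omega(t_0)\le1/4$. The regions $|y_1|\le4s$ and $|y_1|\ge t_0$ contribute $O(1)$. In the remaining region the integrand is at least $c/y_1^2$. Hence
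$$
D_{22}u(0,-s)\ge c\int_{4s}^{t_0}\frac{\omega(t)}t\,dt-C\to\infty\qquad\text{as }s\to0.
$$

\medskip
\noindent\textbf{(c) The constant must depend on $M$.}
Let $\vartheta\in C_0^\infty(B_1)$ with $0\le\vartheta\le1$. Consider the ordered interfaces
$$
x_n=\varepsilon i,\qquad x_n=\varepsilon\big(i+\vartheta(x',\varepsilon i)\big),\qquad i\in\mathbb Z,\ |i|\le1/\varepsilon .
$$
For small $\varepsilon$, their $C^{k+2}$ norms are bounded independently of $\vartheta$. Let $f_\varepsilon$ equal $1$ between two interfaces with the same $i$, and $0$ elsewhere. Then $\pw{f_\varepsilon}\le1$, and $f_\varepsilon\to\vartheta$ weakly-$*$ in $L^\infty$. If \eqref{est} held uniformly in $M$, we could apply it to $\mathcal Nf_\varepsilon$ and let $\varepsilon\to0$. We would get $|D^2\mathcal N\vartheta(0)|\le C$ for all such $\vartheta$. This is false, because the positive part of the kernel of $D_{12}\mathcal N$ is not integrable at the origin. We do not determine the rate of growth in $M$.

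\medskip
\noindent\textbf{(d) Comparison with the formulation in \cite{DX}.}
The H\"older estimate for $D_{xx'}u$ in \cite[Corollary 1.2]{DX} also compares points of different layers. For that quantity the exponent $\mu/(1+\mu)$ is sharp. Indeed, take $h_1=0$, $h_2=\varepsilon+|x'|^{1+\mu}$ for $|x'|\le1$, and $u=\mathcal N\chi_{\cD_1\cap B_1}$. Where $|x'|=\varepsilon^{1/(1+\mu)}$, the interfaces are $2\varepsilon$ apart and their normals make an angle of order $\varepsilon^{\mu/(1+\mu)}$. By \eqref{jump}, in any orthonormal coordinates $D_{xx'}u$ jumps by at least $c\,\varepsilon^{\mu/(1+\mu)}$ across one of them. So the optimal exponent can only be reached layer by layer, as in Theorem \ref{main}.

Finally, take $h_1=0$, $h_2=\varepsilon$, and $f=\chi_{\cD_1}\cos(x_1/\sqrt\varepsilon)$. On any ball of radius $r$, the mean distance of $f$ from a suitable piecewise constant function is at most
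$$
C\min\{r/\sqrt\varepsilon,\sqrt\varepsilon\}\le C\sqrt r.
$$
Thus $f$ has piecewise Dini mean oscillation in the normalization of \cite{DX}, uniformly in $\varepsilon$. Yet for $u=\mathcal N(f\chi_{B_1})$, the Laplacian of $u$ changes by $2$ within $\cD_1$ over a distance $\pi\sqrt\varepsilon$. So under that normalization $D^2u$ has no uniform modulus of continuity in the layers.

\end{document}
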